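\documentclass{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cl}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qu}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newenvironment{claimproof}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\hM}{\widehat{M}}
\DeclareMathOperator{\ed}{ed}

\title{Ergodic Dimension of Hyperbolic Lattices:\\ From Spanning Trees to Contractible Complexes}
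\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\tableofcontents
\newpage

\begin{abstract}
The ergodic dimension of a countable group, introduced by Gaboriau, is the least dimension of an invariant random contractible complex on the group. Dimension one corresponds to invariant spanning trees, which in the plane arise as complements of hyperfinite forests of the dual graph. For manifolds of higher dimension, this duality is known to save one dimension, which leaves the ergodic dimension of hyperbolic lattices undetermined from real dimension four on.

In this paper, we prove that every lattice in $\SU(n,1)$ has ergodic dimension $n$, half the real dimension of complex hyperbolic space. For lattices in $\SO(n,1)$, we show that the ergodic dimension is $2$ if $n=4$, is $3$ if $n=5$, and is at most $n-2$ for every $n\ge4$.
\end{abstract}

\section{Introduction}

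A spanning tree is the smallest contractible object that can be placed on the vertices of a connected graph. When a group acts on the graph and the tree has to be chosen invariantly, such an object may fail to exist, even if we allow randomness. One can then ask for an invariant random contractible complex instead, and try to make its dimension as small as possible. The optimum is the \emph{ergodic dimension} $\ed(\Gamma)$ of the group $\Gamma$, defined by Gaboriau~\cite{Gab02}; see Subsection~\ref{subsec:ed} for details. It is the measurable counterpart of the geometric dimension, and it is an invariant of measure equivalence. In particular, all lattices of a Lie group $G$ have the same ergodic dimension, which we denote by $\ed(G)$.

Planar duality is a basic source of invariant spanning trees. Deleting the edges that cross a one-ended spanning forest of the dual graph leaves a spanning tree. This idea appears in the work of Benjamini, Lyons, Peres and Schramm~\cite{BLPS} and of Gaboriau~\cite{Gab05}, and was developed by Conley, Gaboriau, Marks and Tucker-Drob~\cite{CGMT}. B\'erczi, Borb\'enyi, Lov\'asz and T\'oth~\cite{BBLT} explained it through matroids. The bases of the cycle matroid of a graphing are its hyperfinite essential spanning forests, and they are obtained greedily from orderings. In the planar case, complementation leads to a dual matroid that attains the cost. See also~\cite{BIS} for the general theory of measurable matroids.

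Much less is known above dimension one. Removing the top cells along a dual forest shows that the fundamental group of a compact aspherical $d$-manifold, $d\ge2$, has ergodic dimension at most $d-1$~\cite{CGMT}. Lower bounds come from $\ell^2$-Betti numbers~\cite{Gab02,Gab21}. For real and complex hyperbolic lattices, these results give
\begin{equation}\label{eq:known}
n\le\ed(\SU(n,1))\le 2n-1,\qquad \lceil n/2\rceil\le\ed(\SO(n,1))\le n-1,
\end{equation}
and we are not aware of any better bounds. The two sides meet only for the hyperbolic plane and for hyperbolic $3$-space. Which of them is the truth? We answer this question for all complex hyperbolic lattices, and for real hyperbolic lattices in the first two open dimensions.

\paragraph{Complex hyperbolic lattices.}
Our main result is that the lower bound is attained.

\begin{thm}\label{thm:complex}
For every $n\ge1$, every lattice in $\SU(n,1)$ has ergodic dimension $n$.
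\end{thm}

We derive it from the following more general statement.

\begin{thm}\label{thm:kahler}
Let $M$ be a compact aspherical K\"ahler manifold of complex dimension $n$ whose holomorphic $1$-forms span the cotangent space at every point. Then $\ed(\pi_1(M))\le n$.
\end{thm}

\paragraph{Real hyperbolic lattices.}
Here no complex structure is available. In dimension four we replace it by the combinatorics of a reflection group.

\begin{thm}\label{thm:four}
Every lattice in $\SO(4,1)$ has ergodic dimension $2$.
\end{thm}

Cutting along hyperplanes transfers the improvement to all higher dimensions.

\begin{thm}\label{thm:real}
For every $n\ge4$ we have $\ed(\SO(n,1))\le n-2$. Every lattice in $\SO(5,1)$ has ergodic dimension $3$.
\end{thm}

We do not determine the exact value for larger $n$.

\begin{qu}
Is $\ed(\SO(n,1))=\lceil n/2\rceil$ also for $n\ge6$?
\end{qu}

\paragraph{Orderings and duality.}
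Our method has a planar analogue in the interplay of orderings, hyperfiniteness and duality in~\cite{BBLT}. Suppose that the faces of a planar map are listed in stages $0,1,2,\dots$ so that every face has a neighbour at a later stage. Joining each face to such a neighbour gives a one-ended dual forest, and its complement is a spanning tree. In the language of Morse theory, the ordering has no local maximum, so it builds the plane from cells of dimension at most one. In this form the idea makes sense in any dimension: we look for an invariant ordering in which all critical points have small index. We find it by mapping the space to $\R^r$, pulling back the hyperfinite exhaustion of $\R^r$ by dyadic boxes, and ordering the walls between the boxes.

Several ingredients come from elsewhere. In the complex case, the index is controlled as in the theorem of Andreotti and Frankel~\cite{AF}. Our ordering is modelled on the translation-invariant random entire functions of Weiss~\cite{Weiss}, and uses subharmonic functions supported on strips as in~\cite{BGLS}. Ball quotients with many $1$-forms were studied by Eyssidieux~\cite{Eys}, and Llosa Isenrich and Py~\cite{LP} applied Morse theory to them to find subgroups with exotic finiteness properties. In the real case, we use the Morse theory of Bestvina and Brady~\cite{BB}. Our height functions are of the kind introduced by Jankiewicz, Norin and Wise~\cite{JNW}, and used for the same polytope by Battista and Martelli~\cite{BM}. The induction along hyperplanes follows the pattern of Davis and Okun~\cite{DO}.

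\paragraph{Beyond lattices.}
The upper bounds need no assumption on the covolume. Lemma~\ref{lem:discrete} and Theorem~\ref{thm:gab} below turn them into the following statement.

\begin{cor}
Every discrete subgroup of $\SU(n,1)$ has ergodic dimension at most $n$, and its $\ell^2$-Betti numbers vanish above degree $n$. The same holds for $\SO(4,1)$, with $2$ in place of $n$.
\end{cor}

\section{Preliminaries}

\subsection{Random complexes and ergodic dimension}\label{subsec:ed}

Let $\Gamma$ be a countable group acting freely on a countable set $V$. A \emph{random complex} for $\Gamma$ is a $\Gamma$-invariant Borel probability measure on the space of simplicial complexes with vertices in $V$. The complexes need not use all of $V$, and need not be locally finite. We may always take $V=\Gamma\times\N$. The \emph{ergodic dimension} $\ed(\Gamma)$ is the least $d$ for which some random complex is almost surely contractible and of dimension at most $d$.

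This is a rewording of~\cite[D\'efinition 6.4]{Gab02}. Indeed, the product of the space of complexes with a free action is a free probability measure preserving action. It carries an equivariant field of contractible complexes whose vertex space has a Borel fundamental domain. Conversely, the vertex space of such a field over a free action on $X$ embeds equivariantly in $X\times\Gamma\times\N$.

The next lemma is a form of the invariance under measure equivalence~\cite{Gab02}.

\begin{lem}\label{lem:discrete}
Let $\Gamma$ be a lattice in a Lie group $G$, and let $\Lambda\le G$ be discrete. Then $\ed(\Lambda)\le\ed(\Gamma)$.
\end{lem}
\begin{proof}
Let $\Sigma$ be a random complex for $\Gamma$ on $\Gamma\times\N$. Independently, choose $g$ from a fundamental domain for $G/\Gamma$ according to normalized Haar measure. The complex $g\Sigma$ has its vertices in $g\Gamma\times\N$. Given the coset $g\Gamma$, its law does not depend on the representative $g$, so the law of $g\Sigma$ is $G$-invariant.

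Let $F$ be a Borel set with $G=\bigsqcup_{\lambda\in\Lambda}\lambda F$. By the Lusin--Novikov theorem, there is a Borel map $\nu\colon F\to\N$ that is injective on each set $F\cap x\Gamma$. Rename the vertex $(\lambda x,k)$, where $x\in F$, as $(\lambda,\nu(x),k)$. The renaming is $\Lambda$-equivariant and injective on $g\Gamma\times\N$. Thus we obtain a random complex for $\Lambda$ that is isomorphic to $\Sigma$.
\end{proof}

We write $\beta_k(\Gamma)$ for the $k$th $\ell^2$-Betti number.

\begin{thm}[Gaboriau~\cite{Gab02,Gab21}]\label{thm:gab}
Let $\ed(\Gamma)\le d$. Then $\beta_k(\Gamma)=0$ for $k>d$. Moreover, if $\beta_d(\Lambda)\ne0$ for some subgroup $\Lambda\le\Gamma$, then $\beta_d(\Gamma)\ne0$.
\end{thm}

Cocompact lattices in $\SU(n,1)$ and in $\SO(2n,1)$ have $\beta_n\ne0$, while all $\ell^2$-Betti numbers of cocompact lattices in $\SO(2n+1,1)$ vanish~\cite{Borel,Dod}. The standard arithmetic lattice of $\SO(2n+1,1)$, recalled in Section~\ref{sec:hyperplanes}, contains a cocompact lattice of $\SO(2n,1)$. Hence Theorem~\ref{thm:gab} gives the lower bounds in~\eqref{eq:known}, and it remains to prove upper bounds.

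\subsection{Attaching cells}\label{subsec:cells}

For compact polyhedra $K\subseteq K'$, we write $\dim(K',K)\le d$ if $K'$ is homotopy equivalent, relative to $K$, to a space obtained from $K$ by successively attaching finitely many cells of dimension at most $d$. This relation is transitive.

Cells can be attached within the class of simplicial complexes. If $\alpha$ is a simplicial map from a triangulated $(k-1)$-sphere to a simplicial complex $Y$, then its \emph{simplicial mapping cone} is a simplicial complex that contains $Y$ and is homotopy equivalent to $Y\cup_\alpha D^k$ relative to $Y$. It has finitely many new simplices. Each of them has dimension at most $k$ and contains a new vertex; see~\cite[proof of Theorem 2C.5]{Hatcher}.

\begin{lem}\label{lem:extend}
Let $Y$ be a finite simplicial complex of dimension at most $d$, let $f\colon Y\to K$ be a homotopy equivalence, and let $\dim(K',K)\le d$. Then $f$ extends to a homotopy equivalence $Y'\to K'$ for some finite simplicial complex $Y'\supseteq Y$ of dimension at most $d$.
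\end{lem}
\begin{proof}
It suffices to treat a single cell, attached by $\alpha\colon S^{k-1}\to K$. By simplicial approximation, there is a simplicial map $\alpha'$ from a triangulation of $S^{k-1}$ to $Y$ with $f\alpha'\simeq\alpha$. Let $Y'$ be its simplicial mapping cone, and apply~\cite[Lemmas 3.6 and 3.7]{Milnor}.
\end{proof}

\section{Periodic exhaustions}

In this section, we reduce our problem to a statement about finite covers. Every stage of the ordering will be periodic, and the randomness will consist of a single random shift.

\begin{prop}\label{prop:exhaust}
Let $M$ be a compact aspherical polyhedron with fundamental group $\Gamma$ and universal cover $\wM$. Let $\Gamma=\Gamma_0\ge\Gamma_1\ge\dots$ be normal subgroups of finite index. Let $\emptyset=K_0\subseteq K_1\subseteq\dots\subseteq\wM$, where $K_i$ is $\Gamma_i$-invariant and $K_i/\Gamma_i$ is a compact polyhedron. Assume that
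\begin{enumerate}[label=(\roman*)]\itemsep0em
\item\label{ex:dim} $\dim(K_{i+1}/\Gamma_{i+1},K_i/\Gamma_{i+1})\le d$ for every $i$, and
\item\label{ex:dense} for every compact $C\subseteq\wM$, the proportion of cosets $\gamma\Gamma_i$ with $C\subseteq\gamma K_i$ tends to $1$.
\end{enumerate}
Then $\ed(\Gamma)\le d$.
\end{prop}
\begin{proof}
We first construct simplicial complexes $\emptyset=Y_0\subseteq Y_1\subseteq\dots$ of dimension at most $d$, together with homotopy equivalences $f_i\colon Y_i\to K_i$ extending each other. The group $\Gamma_i$ will act freely on $Y_i$ with a finite simplicial complex as quotient, and $f_i$ will be the lift of a homotopy equivalence $Y_i/\Gamma_i\to K_i/\Gamma_i$.

Given $Y_i$ and $f_i$, the induced map $Y_i/\Gamma_{i+1}\to K_i/\Gamma_{i+1}$ is a homotopy equivalence. By~\ref{ex:dim} and Lemma~\ref{lem:extend}, it extends to a homotopy equivalence $Y'\to K_{i+1}/\Gamma_{i+1}$. Pulling back the covering $K_{i+1}\to K_{i+1}/\Gamma_{i+1}$ gives $Y_{i+1}$ and $f_{i+1}$. The new vertices form finitely many free $\Gamma_{i+1}$-orbits. We identify them with $\Gamma_{i+1}\times J_{i+1}$, where $J_1,J_2,\dots$ are disjoint finite subsets of $\N$. Thus every $Y_i$ is a $\Gamma_i$-invariant complex with vertices in $\Gamma\times\N$.

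Now let $z=(\gamma_i\Gamma_i)_i$ be a Haar random point of $\varprojlim\Gamma/\Gamma_i$. The complex $\gamma_iY_i$ depends only on the coset $\gamma_i\Gamma_i$, and $\gamma_iY_i=\gamma_{i+1}Y_i\subseteq\gamma_{i+1}Y_{i+1}$. Therefore
\[
\Sigma_z=\bigcup_i\gamma_iY_i
\]
is a complex of dimension at most $d$ that depends on $z$ in a Borel and equivariant way. So it is a random complex for $\Gamma$.

The sets $\gamma_iK_i$ increase, so by~\ref{ex:dense}, almost surely every compact subset of $\wM$ lies in one of them. Fix such a $z$; in particular, $\Sigma_z$ is nonempty. The maps $\gamma_if_i\gamma_i^{-1}$ combine to a map $f\colon\Sigma_z\to\wM$. Consider a map $\alpha\colon S^k\to\Sigma_z$ with $k\ge0$. As $\wM$ is contractible, $f\alpha$ is null-homotopic within a compact set. For large $i$, this set lies in $\gamma_iK_i$, and the image of $\alpha$ lies in $\gamma_iY_i$. Since $f\colon\gamma_iY_i\to\gamma_iK_i$ is a homotopy equivalence, $\alpha$ is null-homotopic. By Whitehead's theorem, $\Sigma_z$ is contractible.
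\end{proof}

\section{Complex hyperbolic lattices}

We prove Theorem~\ref{thm:kahler} in Section~\ref{sec:boxes} by exhausting an abelian cover with sublevel sets of plurisubharmonic functions. In Section~\ref{sec:ball}, we apply it to a suitable ball quotient and obtain Theorem~\ref{thm:complex}.

\subsection{Boxes in the abelian cover}\label{sec:boxes}

A smooth real function on a complex manifold is \emph{plurisubharmonic} (psh) if its Levi form is positive semidefinite, and \emph{strictly} psh if this form is positive definite. The real part of a holomorphic function has zero Levi form, and any smooth convex function of it is psh. If $u$ is strictly psh and $\kappa$ is smooth, convex and nondecreasing, then $\kappa(u)$ is psh, and strictly so where $\kappa'(u)>0$. On a manifold of complex dimension $n$, a nondegenerate critical point of a strictly psh function has index at most $n$, because its Hessian cannot be negative definite on a complex line~\cite{A\-F}.

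Let $M$ be as in Theorem~\ref{thm:kahler}, and let $\Gamma=\pi_1(M)$. A basis $\chi_1,\dots,\chi_r$ of $\mathrm{Hom}(\Gamma,\Z)$ defines a surjection $\chi\colon\Gamma\to\Z^r$. Put $\hM=\wM/\ker\chi$. By Hodge theory, holomorphic $1$-forms on $M$ are closed, and taking real parts identifies them with $H^1(M;\R)$. Let $\omega_j$ be the form corresponding to $\chi_j$. Its periods vanish on $\ker\chi$, so on $\hM$ it has a holomorphic primitive $w_j=h_j+\sqrt{-1}\,k_j$. The map
\[
h=(h_1,\dots,h_r)\colon\hM\to\R^r
\]
is proper, and it carries the deck action of $\Z^r$ to the action by translations. The $\omega_j$ span every cotangent space, so the function $\varrho=\sum_jh_j^2$ is strictly psh.

Consider the compact sets $B_i=h^{-1}([0,2^i]^r)$, and let $\partial B_i$ denote the preimage of the boundary of the cube. A function on $B_i$ is called smooth if it extends smoothly to a neighbourhood.

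\begin{lem}\label{lem:psh}
There are smooth strictly psh functions $\psi_i$ on $B_i$ and numbers $c_0<c_1<\dots$ for which the sets $D_i=\{z\in B_i\mid\psi_i(z)\le c_i\}$ have the following properties.
\begin{enumerate}[label=(\alph*)]\itemsep0em
\item\label{psh:a} $D_0=\emptyset$, $D_i\cap\partial B_i=\emptyset$, and $c_i$ is a regular value of $\psi_i$.
\item\label{psh:b} $D_i\supseteq h^{-1}([1,2^i-1]^r)$.
\item\label{psh:c} $c_i$ is a regular value of $\psi_{i+1}$, and $\{\psi_{i+1}\le c_i\}$ is the union $D_i'$ of the translates of $D_i$ by the vectors in $\{0,2^i\}^r$.
\end{enumerate}
\end{lem}
\begin{proof}
Start with $\psi_0=\varrho$ and $c_0=-1$. Suppose that $\psi_i$ and $c_i$ are given, and write $m=2^i$ and $B=B_{i+1}$. The \emph{wall} $Z=\bigcup_j\{z\in B\mid h_j(z)=m\}$ cuts $B$ into translates of $B_i$. The corresponding translates of $\psi_i$ define a smooth strictly psh function $\psi$ on $B\setminus Z$, with $\{\psi\le c_i\}=D_i'$. By~\ref{psh:a} and compactness, there is $0<\delta<1/2$ such that, on $D_i'$, each $h_j$ stays at distance more than $2\delta$ from $\{0,m,2m\}$.

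\begin{cl}\label{cl:wall}
There is a smooth psh function $\theta\ge0$ on $B$ that vanishes near $D_i'$, is positive on $Z$, and is strictly psh wherever it is positive.
\end{cl}
\begin{claimproof}
The function
\[
u_j=\operatorname{Re}\cos\frac{w_j-m}{\delta}=\cos\frac{h_j-m}{\delta}\,\cosh\frac{k_j}{\delta}
\]
has zero Levi form. It is at least $1$ where $h_j=m$, and it vanishes where $|h_j-m|=\pi\delta/2$. Choose $\eps>0$ with $\eps\varrho<1/4$ on $B$. Let $\kappa$ be smooth and convex, with $\kappa=0$ on $(-\infty,1/2]$ and $\kappa'>0$ on $(1/2,\infty)$. Define $\theta_j=\kappa(u_j+\eps\varrho)$ on the slab $\{|h_j-m|\le\pi\delta/2\}$, and $\theta_j=0$ elsewhere. Near the boundary of the slab we have $u_j+\eps\varrho<1/2$, so $\theta_j$ is smooth. As $\pi\delta/2<2\delta$, the sum $\theta=\sum_j\theta_j$ has the required properties.
\end{claimproof}

Take a smooth function $\eta\colon B\to[0,1]$ that vanishes near $Z$ and equals $1$ outside a compact subset $E$ of $\{\theta>0\}$. Then $\eta\psi$ is smooth on $B$. Put
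\[
\psi'=\eta\psi+C\theta .
\]
On $E$, both $\theta$ and its Levi form are uniformly positive. So for large $C$, the function $\psi'$ is strictly psh and greater than $c_i$ there. Outside $E$ we have $\psi'=\psi+C\theta$, which is strictly psh and at least $\psi$. Near $D_i'$ we have $\psi'=\psi$. Hence $\psi'$ is strictly psh on $B$, and $\{\psi'\le c_i\}=D_i'$.

Choose $c'>\max(c_i,\max_B\psi')$. Let $\tau\ge0$ be a smooth convex function on $\R$ whose zero set is $[\delta,2m-\delta]$. Set
\[
\psi_{i+1}=\psi'+C'\sum_j\tau(h_j),
\]
with $C'$ so large that $\psi_{i+1}>c'+1$ on $\partial B$. By Sard's theorem, $\psi_{i+1}$ has a regular value $c_{i+1}\in(c',c'+1)$. This gives~\ref{psh:a}. On $h^{-1}([\delta,2m-\delta]^r)$ we have $\psi_{i+1}=\psi'<c_{i+1}$, which gives~\ref{psh:b}. Finally, $\psi_{i+1}\ge\psi'$ everywhere and $\psi_{i+1}=\psi$ near $D_i'$, which gives~\ref{psh:c}.
\end{proof}

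\begin{proof}[Proof of Theorem~\ref{thm:kahler}]
Let $\Gamma_i=\chi^{-1}(2^i\Z^r)$. By~\ref{psh:a}, the translates of $D_i$ by $2^i\Z^r$ are pairwise disjoint. Let $K_i$ be the preimage of their union in $\wM$. By~\ref{psh:c}, we have $K_i\subseteq K_{i+1}$, and the pair $(K_{i+1}/\Gamma_{i+1},K_i/\Gamma_{i+1})$ is homeomorphic to $(D_{i+1},D_i')$.

The sets $D_i'$ and $D_{i+1}$ are compact sublevel sets of $\psi_{i+1}$ at regular values. A $C^2$-small perturbation, supported between the two levels, makes all critical points there nondegenerate and keeps the function strictly psh. These critical points have index at most $n$. Morse theory~\cite{Milnor} now gives $\dim(D_{i+1},D_i')\le n$, which is condition~\ref{ex:dim} of Proposition~\ref{prop:exhaust}.

To check~\ref{ex:dense}, let $C\subseteq\wM$ be compact, and suppose that the lift of $h$ maps $C$ into $[-R,R]^r$. By~\ref{psh:b}, we have $C\subseteq\gamma K_i$ whenever every coordinate of $\chi(\gamma)$ is at distance at least $R+1$ from $2^i\Z$. The proportion of cosets violating this is at most $r(2R+3)2^{-i}$. Thus Proposition~\ref{prop:exhaust} applies with $d=n$.
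\end{proof}

\subsection{Ball quotients}\label{sec:ball}

Let $\mathbb{B}$ be the unit ball of $\mathbb{C}^n$, on which $\SU(n,1)$ acts by biholomorphisms. The following lemma is known~\cite{Eys,LP}; we include the short argument.

\begin{lem}\label{lem:ball}
There is a torsion-free cocompact lattice $\Gamma\le\SU(n,1)$ such that the holomorphic $1$-forms of $\mathbb{B}/\Gamma$ span the cotangent space at every point.
\end{lem}
\begin{proof}
By a theorem of Kazhdan~\cite{Kazhdan}, see also~\cite[Chapter VIII]{BW}, there is a torsion-free cocompact arithmetic lattice $\Gamma^*\le\SU(n,1)$ with positive first Betti number. So $\mathbb{B}$ carries a nonzero $\Gamma^*$-invariant holomorphic $1$-form $\omega$. For $z\in\mathbb{B}$, the covectors $(g^*\omega)_z$ with $g\in\SU(n,1)$ span a nonzero subspace that is invariant under the stabilizer of $z$. The stabilizer acts irreducibly on the cotangent space, so they span all of it.

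The commensurator of $\Gamma^*$ is dense, because $\Gamma^*$ is arithmetic. By continuity and compactness, the commensurator has a finite subset $F$ such that the forms $g^*\omega$, $g\in F$, span the cotangent spaces over a compact fundamental domain of $\Gamma^*$. Each of these forms is fixed by a finite index subgroup of $\Gamma^*$. Hence their $\Gamma^*$-translates make up a finite set, which spans the cotangent space at every point of $\mathbb{B}$. Let $\Gamma$ be the subgroup of $\Gamma^*$ fixing every member of this set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
For $\Gamma$ as in Lemma~\ref{lem:ball}, the quotient $\mathbb{B}/\Gamma$ is a compact aspherical K\"ahler manifold. So $\ed(\Gamma)\le n$ by Theorem~\ref{thm:kahler}. Lemma~\ref{lem:discrete} extends this to all lattices, and the reverse inequality is part of~\eqref{eq:known}.
\end{proof}

\section{Real hyperbolic lattices}

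In Section~\ref{sec:coxeter}, we introduce a reflection group in dimension four and study the link of its Davis complex. In Section~\ref{sec:order}, we give a combinatorial substitute for Claim~\ref{cl:wall} and prove Theorem~\ref{thm:four}. Theorem~\ref{thm:real} is proved in Section~\ref{sec:hyperplanes}.

\subsection{A right-angled reflection group}\label{sec:coxeter}

Let $S$ be the set of the ten $2$-element subsets of $[5]=\{1,\dots,5\}$, and write $ab$ for $\{a,b\}$. Let $W$ be the right-angled Coxeter group generated by $S$ in which two generators commute exactly when they intersect. This is the reflection group of a right-angled polytope of finite volume in $\Hyp^4$; see~\cite{RT,PV,BM}. Its commutator subgroup $\Gamma$, the kernel of $W\to(\Z/2\Z)^S$, is therefore a lattice in $\SO(4,1)$.

Let $L$ be the simplicial complex on $S$ whose simplices are the intersecting families. Its maximal simplices are the five tetrahedra $T_a=\{ab\mid b\ne a\}$ and the ten triangles $\{ab,ac,bc\}$. The \emph{Davis complex} $X$ is the cube complex with vertex set $W$ that has a cube on each coset $v\langle T\rangle$, where $T$ is a simplex of $L$. It is contractible, and every vertex link is $L$; see~\cite{Davis}. The group $\Gamma$ acts on $X$ freely and cocompactly, and distinct vertices of a cube lie in distinct $\Gamma$-orbits.

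\begin{lem}\label{lem:link}
Let $D$ be a subcomplex of $L$ with the following properties.
\begin{enumerate}[label=(\arabic*)]\itemsep0em
\item\label{lk:1} For every $j\in[5]$, some generator avoiding $j$ is not a vertex of $D$.
\item\label{lk:2} If $D$ contains the boundary of a tetrahedron, then it contains the tetrahedron.
\end{enumerate}
Then $D$ collapses to a complex of dimension at most $1$.
\end{lem}
\begin{proof}
By~\ref{lk:1}, the missing generators include two disjoint sets or a triple $\{ab,ac,bc\}$. By symmetry, we may assume that $D$ misses $12$ and $34$, or that it misses $12$, $13$ and $23$.

In the first case, the only possible tetrahedron is $T_5$. The possible triangles outside $T_5$ are
\[
\{13,14,15\},\quad\{23,24,25\},\quad\{13,23,35\},\quad\{14,24,45\},
\]
and the triangles $\{ab,a5,b5\}$ with $a\in\{1,2\}$ and $b\in\{3,4\}$. In each displayed triangle, the first two vertices span an edge that lies in no other triangle of $D$. So we can collapse those that belong to $D$. After this, each triangle $\{ab,a5,b5\}$ of $D$ can be collapsed through its edge $\{ab,a5\}$.

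In the second case, the possible tetrahedra are $T_4$ and $T_5$, and they share only a vertex. The possible triangles outside them are $\{a4,a5,45\}$ with $a\le3$. These can be collapsed through their edges $\{a4,a5\}$.

In both cases, the remaining triangles lie in edge-disjoint tetrahedra. By~\ref{lk:2}, the part of $D$ in such a tetrahedron is either all of it, or a proper subcomplex of its boundary. Either way, it collapses to dimension at most $1$.
\end{proof}

By a \emph{pair} we mean a set $p=\{s,s'\}$ of two disjoint generators; there are $15$ pairs. Sending all other generators to the identity gives a retraction of $W$ onto the infinite dihedral group $\langle s,s'\rangle$. We identify the Cayley graph of this group with $\Z$, the identity being $0$, and obtain a \emph{height function} $h_p\colon W\to\Z$. The following properties are immediate.
\begin{itemize}\itemsep0em
\item For $v\in W$, one of $h_p(vs)$ and $h_p(vs')$ equals $h_p(v)+1$, and the other equals $h_p(v)-1$. The parity of $h_p(v)$ decides which is which.
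\item $h_p(vu)=h_p(v)$ for every generator $u\notin p$.
\item $h_p(\gamma v)=h_p(\gamma)+h_p(v)$ for $\gamma\in\Gamma$, and $h_p(\Gamma)=4\Z$.
\end{itemize}
A simplex of $L$ contains at most one member of $p$. Hence, on a cube, $h_p$ is either constant, or takes two consecutive values on two opposite facets.

\subsection{Ordering the walls}\label{sec:order}

The boxes are now defined by the $15$ height functions. Put
\[
A_i=\{v\in W\mid h_p(v)\notin2^i\Z\text{ for all }p\},\qquad
\Gamma_i=\{\gamma\in\Gamma\mid h_p(\gamma)\in2^i\Z\text{ for all }p\}.
\]
Let $K_i$ be the union of the cubes of $X$ that have all their vertices in $A_i$. Then $K_i$ is $\Gamma_i$-invariant, and $\emptyset=K_0\subseteq K_1\subseteq\dots$.

\begin{prop}\label{prop:order}
For every $i$ we have $\dim(K_{i+1}/\Gamma_{i+1},K_i/\Gamma_{i+1})\le2$.
\end{prop}
\begin{proof}
Write $m=2^i$ and $N=A_{i+1}\setminus A_i$. For $v\in A_{i+1}$, let $\bar h_p(v)\in\{1,\dots,2m-1\}$ be the residue of $h_p(v)$ modulo $2m$. These residues are $\Gamma_{i+1}$-invariant. Since the residue $0$ is excluded, $\bar h_p$ and $h_p$ have the same increment between any two vertices of $A_{i+1}$ that lie in a common cube. The set $N$ is the union of the \emph{walls} $\{v\in A_{i+1}\mid\bar h_p(v)=m\}$.

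We define a function $\ell_p$ from $A_{i+1}$ to the lexicographically ordered set $\Z^2$, to be used on the wall of $p$. After relabelling $[5]$, we may assume that $p=\{12,34\}$. Put
\[
f_1=\bar h_{\{23,45\}},\quad f_2=\bar h_{\{14,35\}},\quad f_3=\bar h_{\{24,15\}},\quad f_4=\bar h_{\{13,25\}},\quad f_5=\bar h_{\{14,23\}}.
\]
The pair of $f_j$ consists of generators avoiding $j$. The pairs of $f_1,\dots,f_4$ partition $S\setminus p$. Call $v$ a \emph{ridge vertex} if the generator $24$ decreases $h_{\{24,15\}}$ at $v$ and the generator $13$ decreases $h_{\{13,25\}}$ at $v$. This depends only on the parities of $f_3(v)$ and $f_4(v)$. Let
\[
\ell_p=\begin{cases}
(f_3+f_4,\ f_5)&\text{at ridge vertices},\\
(f_3+f_4,\ f_1+f_2)&\text{at all other vertices}.
\end{cases}
\]

Fix a linear order on the pairs. For $v\in N$, let $p(v)$ be the largest pair whose wall contains $v$. Order the finitely many $\Gamma_{i+1}$-orbits in $N$ first by $p(v)$ and then by $\ell_{p(v)}(v)$, breaking ties arbitrarily. We regard the vertices of $A_i$ as earlier than those of $N$, and the vertices outside $A_{i+1}$ as later. For $v\in N$, let $D(v)\subseteq L$ consist of the simplices $T$ such that every other vertex of the cube $v\langle T\rangle$ is earlier than $v$.

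We record one observation. Let $v\in N$, $p=p(v)$ and $u\in S\setminus p$. If $vu\in A_{i+1}$, then $vu$ is in the wall of $p$, so $p(vu)\ge p$. Consequently,
\begin{equation}\label{eq:later}
vu\text{ is later than }v\quad\text{if}\quad vu\notin A_{i+1}\ \text{ or }\ \ell_p(vu)>\ell_p(v).
\end{equation}

\begin{cl}
For every $v\in N$, the complex $D(v)$ satisfies both conditions of Lemma~\ref{lem:link}.
\end{cl}
\begin{claimproof}
We may assume that $p=p(v)=\{12,34\}$. For condition~\ref{lk:1}, we have to find, for each $j$, a generator $u$ avoiding $j$ such that $vu$ is later than $v$. All generators chosen below lie outside $p$. By~\eqref{eq:later}, it suffices to check that they increase $\ell_p$ provided that $vu\in A_{i+1}$.

Suppose first that $v$ is not a ridge vertex. For $j\in\{3,4\}$, one generator in the pair of $f_j$ increases $f_3+f_4$. For $j=5$, one of $24$ and $13$ increases $f_3+f_4$. For $j\in\{1,2\}$, one generator in the pair of $f_j$ increases $f_1+f_2$. It leaves $f_3$ and $f_4$ unchanged, so it leads to another non-ridge vertex and increases $\ell_p$.

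Suppose next that $v$ is a ridge vertex. Then both $15$ and $25$ increase $f_3+f_4$. The first avoids $2$, $3$ and $4$, and the second avoids $1$. For $j=5$, one of $14$ and $23$ increases $f_5$. It leaves $f_3$ and $f_4$ unchanged, so it leads to another ridge vertex and increases $\ell_p$.

Assume now that condition~\ref{lk:2} fails for a tetrahedron $T_a$. Let $w$ be the vertex opposite to $v$ in the $4$-cube $v\langle T_a\rangle$. Then $w$ is the only vertex of this cube that is later than $v$. If $w\notin A_{i+1}$, then $h_q(w)\in2m\Z$ for some pair $q$. As $h_q$ is constant on a facet through $w$, the cube has at least eight vertices outside $A_{i+1}$, a contradiction. So the whole cube lies in $A_{i+1}$. If $p(w)>p$, then in the same way a facet through $w$ lies in the wall of $p(w)$, and all its vertices are later than $v$. Thus $p(w)=p$.

It follows that $h_p(w)=h_p(v)$, so $T_a$ contains neither $12$ nor $34$. Hence $T_a=\{15,25,35,45\}$. By~\eqref{eq:later}, neither $15$ nor $25$ increases $f_3+f_4$ at $v$, so both decrease it. Then $(f_3+f_4)(w)=(f_3+f_4)(v)-2$, and $w$ is earlier than $v$. This is again a contradiction.
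\end{claimproof}

Now pass from $K_i/\Gamma_{i+1}$ to $K_{i+1}/\Gamma_{i+1}$ by adding the orbits in $N$ one by one, each with the cubes in which it is the latest vertex. Adding the orbit of $v$ attaches a cone over $D(v)$. By Lemma~\ref{lem:link}, this is equivalent, up to homotopy relative to the part already built, to attaching a cone over a possibly empty graph. Such a cone consists of cells of dimension at most $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
We apply Proposition~\ref{prop:exhaust} to $M=X/\Gamma$ with $d=2$. Condition~\ref{ex:dim} is Proposition~\ref{prop:order}. For~\ref{ex:dense}, let $C\subseteq X$ be compact, and let $F$ be the vertex set of a finite subcomplex containing $C$. We have $C\subseteq\gamma K_i$ unless $h_p(\gamma)\equiv h_p(v)\pmod{2^i}$ for some pair $p$ and some $v\in F$. Since $h_p(\Gamma)=4\Z$, each of these $15|F|$ congruences holds for a proportion at most $4\cdot2^{-i}$ of the cosets. Thus $\ed(\Gamma)\le2$. Lemma~\ref{lem:discrete} and the lower bound in~\eqref{eq:known} complete the proof.
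\end{proof}

\begin{rem}
The complexes built in Proposition~\ref{prop:exhaust} depend only on a point of $\varprojlim\Gamma/\Gamma_i$. So for the lattices of Sections~\ref{sec:ball} and~\ref{sec:coxeter}, the ergodic dimension is attained by the action on the profinite completion.
\end{rem}

\subsection{Cutting along hyperplanes}\label{sec:hyperplanes}

We first bound the ergodic dimension of a group acting on a tree.

\begin{lem}\label{lem:tree}
Let a countable torsion-free group $\Gamma$ act without inversions on a countable tree $T$. If $\ed(\Gamma_v)\le d$ for every vertex $v$ and $\ed(\Gamma_e)\le d-1$ for every edge $e$, then $\ed(\Gamma)\le d$.
\end{lem}
\begin{proof}
For a representative $a$ of each orbit of vertices and of edges, take an optimal contractible random complex for the stabilizer $\Gamma_a$, and translate its law along the orbit. Sampling independently on disjoint vertex sets, we obtain a $\Gamma$-invariant random family $(\Sigma_a)$ indexed by all vertices and edges of $T$. Its vertices lie in a countable free $\Gamma$-set.

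For each edge $e$ and each endpoint $v$ of $e$, we construct a contractible complex $C_{e,v}\supseteq\Sigma_e\cup\Sigma_v$ of dimension at most $d$. Start from $C=\Sigma_v$, and add the simplices of $\Sigma_e$ in order of dimension. Suppose that $C$ is contractible and contains the $(k-1)$-skeleton of $\Sigma_e$. For each $k$-simplex $\sigma$ of $\Sigma_e$, the complex $C\cup\sigma$ is homotopy equivalent to $S^k$. Choose a simplicial map from a triangulated $k$-sphere to $C\cup\sigma$ that has degree $\pm1$ over $\sigma$. This map is a homotopy equivalence, so its simplicial mapping cone is contractible, and therefore deformation retracts to $C$. (For $k=0$, we simply join $\sigma$ to $C$ by a path.) Attaching all these cones, on disjoint sets of new vertices, keeps the complex contractible. The new simplices have dimension at most $k+1\le d$.

These choices can be made in a Borel and equivariant way. Indeed, $\Gamma$ is torsion-free, so it acts freely on the possible triples $(e,v,\sigma)$. For a representative of each orbit, enumerate the countably many candidate maps, and translate the enumeration along the orbit. Then always take the first map that works. The new vertices again lie in a countable free $\Gamma$-set.

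The union of all $\Sigma_v$ and $C_{e,v}$ is thus a random complex for $\Gamma$ of dimension at most $d$. It consists of contractible complexes glued along contractible subcomplexes in the pattern of a tree, so it is contractible.
\end{proof}

\begin{prop}\label{prop:step}
For $n\ge3$ we have $\ed(\SO(n,1))\le\ed(\SO(n-1,1))+1$.
\end{prop}
\begin{proof}
We recall a construction of Millson~\cite{Millson}. Let $\cO=\Z[\sqrt2]$, and let $Q=x_1^2+\dots+x_n^2-\sqrt2\,x_{n+1}^2$, with associated bilinear form $\langle\cdot,\cdot\rangle$. The Galois conjugate of $Q$ is positive definite, and the group $\Gamma^*$ of $\cO$-points of the identity component of $\SO(Q)$ is a cocompact lattice. Each vector $v$ with $Q(v)>0$ defines a hyperplane $H_v$ of $\Hyp^n$.

As $\cO^{n+1}$ is dense in $\R^{n+1}$, finitely many hyperplanes $H_v$ with $v\in\cO^{n+1}$ bound a compact polytope whose interior contains a fundamental domain of $\Gamma^*$. Let $U$ be the union of the $\Gamma^*$-orbits of these vectors. The hyperplanes $H_v$, $v\in U$, cut $\Hyp^n$ into bounded pieces. They form a locally finite family, since those $v\in U$ for which $H_v$ meets a given compact set are bounded under both real embeddings of $\cO$.

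Let $\Gamma\le\Gamma^*$ be the principal congruence subgroup of a large level $t\in\N$; it is torsion-free. Suppose that $\gamma\in\Gamma$, $v\in U$, and $\gamma H_v$ meets $H_v$. Then $|\langle v,\gamma v\rangle|\le Q(v)$, and the conjugate inequality holds by Cauchy--Schwarz. So the element $\langle v,\gamma v\rangle-Q(v)$ of $t\cO$ is bounded under both embeddings, independently of $t$, and for large $t$ it must vanish. Positive definiteness of the conjugate form then gives $\gamma v=v$. Therefore our hyperplanes fall into finitely many $\Gamma$-orbits $\cH_1,\dots,\cH_k$, each consisting of pairwise disjoint hyperplanes. Moreover, the stabilizer of $H_v$ in $\Gamma$ fixes $v$. So it preserves both sides of $H_v$, and is a discrete subgroup of a copy of $\SO(n-1,1)$.

Put $d=\ed(\SO(n-1,1))+1$. We show by downward induction on $i$ that $\ed(\Gamma_\Omega)\le d$ for every component $\Omega$ of the complement of the hyperplanes in $\cH_1\cup\dots\cup\cH_i$, where $\Gamma_\Omega$ is the stabilizer of $\Omega$. For $i=k$, the component is bounded and its stabilizer is trivial. Let $i<k$. The hyperplanes of $\cH_{i+1}$ that meet the convex set $\Omega$ are pairwise disjoint, so they cut it into pieces arranged in a tree. The group $\Gamma_\Omega$ acts on this tree without inversions. The vertex stabilizers have ergodic dimension at most $d$ by induction. The edge stabilizers have ergodic dimension at most $d-1$ by Lemma~\ref{lem:discrete}. Hence Lemma~\ref{lem:tree} gives $\ed(\Gamma_\Omega)\le d$. For $i=0$ we have $\Gamma_\Omega=\Gamma$, and the proposition follows.
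\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
The bound $\ed(\SO(n,1))\le n-2$ follows by induction from Theorem~\ref{thm:four} and Proposition~\ref{prop:step}. For $n=5$, it matches the lower bound $\lceil 5/2\rceil=3$ in~\eqref{eq:known}.
\end{proof}

\end{document}
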